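\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rh}{\emph{Rheal}}

\begin{document}
\title{Rheal: Self-healing Ramanujan Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how good an expander a network can remain while an omniscient adversary inserts and deletes its nodes. Earlier self-healing algorithms guarantee some constant spectral gap. We show that the Ramanujan bound itself can be guaranteed. For every even $d\ge4$ we give a deterministic distributed algorithm, \Rh, after each of whose repairs the network is simple and $d$-regular, with every nontrivial eigenvalue less than $2\sqrt{d-1}$ in absolute value. In the worst case a repair changes $O(d)$ edges and takes $O(\log n)$ rounds and messages.

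The algorithm rests on a new theorem about Ramanujan graphs. For every $d\ge3$ there is a sequence of $d$-regular Ramanujan graphs, one of each sufficiently large admissible size, in which consecutive graphs differ in $O(d)$ edges. For even $d$, almost every step changes exactly $3d/2$ edges, the least possible.
\end{abstract}

\section{Introduction}

A peer-to-peer network is never finished. Nodes arrive, leave and are attacked, and the survivors must restore the topology with a few quick changes. The topology one wants is a sparse expander, because the spectral gap controls diameter, mixing time and congestion.

The algorithm Xheal of Pandurangan and Trehan~\cite{xheal} heals a network by placing regular expanders among the neighbors of deleted nodes. Its central task is to maintain a regular expander under insertions and deletions. Xheal does this with a randomized construction, and its authors ask for a deterministic one. They also ask which global properties can be maintained at all by small repairs.

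We treat the most demanding spectral property. A $d$-regular graph is \emph{Ramanujan} if its nontrivial eigenvalues are at most $2\sqrt{d-1}$ in absolute value, and no smaller constant is possible for large graphs~\cite{nilli}. The property is fragile. A random regular graph lacks it with probability about $0.31$, and Ramanujan graphs of every degree and all large sizes were shown to exist only in 2024~\cite{hmy2}. That result treats each size separately. We show that these graphs can be grown and shrunk one node at a time.

\medskip\noindent{\bf Our Model:}
In each step an adversary who knows the whole state inserts or deletes one node, and the nodes then add and drop edges. As in~\cite{lawsiu,dex,dsv}, the algorithm controls all edges of the expander. Section~\ref{sec:model} has the details.

\medskip\noindent{\bf Our Results:}
For every even $d\ge 4$ and all network sizes $n\ge n_0(d)$, \Rh\ deterministically guarantees the following (Theorems~\ref{th:main} and~\ref{th:dist}).
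1) \emph{Spectrum:} every nontrivial eigenvalue has absolute value at most $2\sqrt{d-1}-n^{-2/3+c}$, where $c=c(d)>0$. This margin is larger than the fluctuations of a random regular graph.
2) \emph{Degree:} every node has exactly $d$ neighbors.
3) \emph{Cost:} each repair changes $O(d)$ edges and uses $O(\log n)$ rounds and messages.
The underlying sequence of graphs also exists for odd $d$, where nodes must be added in pairs.

The idea is to follow a randomly growing regular graph and keep correcting it. Its extreme eigenvalues overshoot $2\sqrt{d-1}$ by at most about $n^{-2/3}$. A suitably biased random switch of two edges moves all of them inward by about $1/n$ on average, so about $n^{1/3}$ switches repair the graph. Each later insertion also moves them by about $1/n$, which could destroy the repair before a new one is ready. However, the mean effect of a random insertion vanishes exactly at $\pm2\sqrt{d-1}$. A repair therefore lasts longer than it takes to install its successor, one switch per step.

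\medskip\noindent{\bf Related Work:}
The Forgiving Graph~\cite{fg} maintains degree and stretch, and Xheal adds expansion. The expanders in Xheal are those of Law and Siu~\cite{lawsiu}, which come close to the Ramanujan bound with high probability against an oblivious adversary. DEX~\cite{dex} guarantees constant degree and some constant gap against an adaptive adversary. Closest to our work, Dinitz, Schapira and Valadarsky~\cite{dsv} construct an explicit sequence of regular expanders with $O(d)$ changes per added node, and turn it into a deterministic self-healing algorithm. Their graphs do not reach the Ramanujan bound. We borrow their way of passing from a sequence to a protocol. Random local flips produce expanders from arbitrary connected regular graphs of polylogarithmic degree~\cite{ablmo,giak}, again without the optimal gap.

Ramanujan graphs were first built algebraically~\cite{lps}, and bipartite ones of every degree by interlacing~\cite{mss}. Alon~\cite{alon} obtains near-Ramanujan graphs of every size by modifying a graph at far-apart, tree-like places, and our modifications are of this kind. We use the results of Huang, McKenzie and Yau~\cite{hy,hmy1} on random regular graphs as black boxes. Expanding a resolvent around its value on the tree after a switch is also a basic tool in their work. The new ingredients are the biased repair, the proof that it survives growth, and the handover from one repair to the next.

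\subsection{Preliminaries}

Fix $d\ge3$, and put $q=d-1$ and $\rho=2\sqrt q$. Sizes $n$ are large and have $nd$ even. Constants hidden in $O(\cdot)$ and $\lesssim$ may depend on $d$, except in the expression $O(d)$. Let $\Omega_n$ be the set of simple $d$-regular graphs on $[n]$. For a graph with adjacency matrix $A$, the \emph{nontrivial} eigenvalues are all but one copy of $d$, and $\lambda(G)$ is their largest absolute value. We write $J$ for the all-ones matrix, $e_x$ for a coordinate vector, and $\preceq$ for the semidefinite order.

A uniform graph in $\Omega_n$ contains $k$ specified edges with probability $O(n^{-k})$, for fixed $k$~\cite{wormald}. Hence the number $X(G)$ of cycles of length at most $4$ has bounded moments.

On the infinite $d$-regular tree, $(z-A)^{-1}(x,y)=u^{1+\mathrm{dist}(x,y)}/(1-u^2)$, where $u$ is the smaller root of $qu^2-zu+1=0$. For $z=\pm\rho+i\kappa$ with $\kappa$ small, $u=\pm q^{-1/2}+O(\sqrt\kappa)$.

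\begin{theorem}[\cite{hy,hmy1}]\label{th:box}
There is $b=b(d)>0$ such that for every $\eps>0$ and all large $n$, with $\mu=n^{-2/3+\eps}$, a uniform $G\in\Omega_n$ has the following properties with probability at least $1-n^{-9/10}$.
\begin{enumerate}
\item[(G1)] $\lambda(G)\le\rho+\mu$, and for every $x\ge\mu$ at most $O(nx^{3/2})$ nontrivial eigenvalues have absolute value at least $\rho-x$.
\item[(G2)] Every unit eigenvector $\phi$ has $\|\phi\|_\infty^2\le n^{-1+\eps}$.
\item[(G3)] For $z=\pm\rho+in^{-1/2}$, and for all but at most $n^{1/10}$ \emph{exceptional} edges, the $2\times2$ submatrix of $(z-A)^{-1}$ on the edge is within $n^{-b}$ of its value on the tree.
\end{enumerate}
\end{theorem}

Property (G1) follows from the rigidity theorem of~\cite{hmy1}. That theorem places each nontrivial eigenvalue within $n^{-2/3+o(1)}$ of its Kesten--McKay quantile, and the Kesten--McKay law has mass $O(x^{3/2})$ within $x$ of $\pm\rho$. Property (G2) is the delocalization theorem of~\cite{hy}. Property (G3) is the entrywise local law of~\cite{hy}, applied to edges with tree neighborhoods.

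We fix a rational $\eps$ with $0<\eps\le\min(b/100,1/1000)$, and call a graph \emph{good} if it satisfies (G1)--(G3).

\section{Node Insert, Delete, and Network Repair Model}\label{sec:model}

Each node is a processor with an $O(\log n)$-bit address. Preprocessing may set up the initial network, and the size never falls below a constant $n_0(d)$. In each step the adversary either inserts a node, which learns the address of some existing node, or deletes a node, whose neighbors are notified. The adversary then waits until the repair ends.

Repairs proceed in synchronous rounds. As in the implementation of Xheal, local computation is free, and a node may send a message directly to an address that it knows. Our messages have $O(\log n)$ bits, and between repairs a node stores $O(1)$ addresses.

\medskip\noindent{\bf Success metrics:} (1) the degree; (2) the value $\lambda(G)$ after each repair; (3) the number of edges added or dropped in a repair; (4) the rounds and messages of a repair. All are measured in the worst case.

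\section{The algorithm}\label{sec:alg}

\Rh\ fixes graphs $F_n$ in advance and keeps the network isomorphic to $F_n$ whenever it has $n$ nodes. This section defines the graphs by a random experiment that does not involve the adversary. Section~\ref{sec:dist} fixes a successful outcome and gives the protocol.

Let $s=1$ if $d$ is even and $s=2$ if $d$ is odd, and let $r=sd/2$. A \emph{patch} is one of two operations on vertex-disjoint edges.
\begin{itemize}
\item A \emph{switch} on directed edges $(a,a')$ and $(y,y')$ replaces them by $ay$ and $a'y'$.
\item An \emph{insertion} deletes $r$ edges, splits their endpoints into $s$ groups of size $d$, and joins each group to a new vertex.
\end{itemize}
A \emph{uniform} patch has independent uniform directed edges and, for an insertion, an independent uniform grouping. Two edges are \emph{close} if their distance is at most $1$. For a graph of size $n$ we use the parameters
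\[
\mu=n^{-2/3+\eps},\qquad m=\lceil n^{1/3+5\eps}\rceil,\qquad t=\lceil n^{1/3+6\eps}\rceil,\qquad \kappa=n^{-1/2}.
\]
A sign $\sigma=\pm1$ selects one end of the spectrum. For a good graph put
\[
H_\sigma=(\rho-\mu)I-\sigma A+\mathbf 1_{\{\sigma=1\}}\frac dnJ,\qquad \Gamma_\sigma=(H_\sigma+\kappa I)^{-1}.
\]
The matrix $H_\sigma$ commutes with $A$ and has eigenvalue at least $1$ on the constant vector. By (G1), $H_\sigma\succeq-2\mu I$, so $\Gamma_\sigma\succ0$.

\medskip\noindent{\bf Step 1: The reference sequence.}
For $G\in\Omega_n$ and $G'\in\Omega_{n+s}$, write $G\lhd G'$ if the subgraph of $G'$ induced on $[n]$ is contained in $G$. Let
\[
w(G')=|\{G:G\lhd G'\}|,\qquad Z(G)=\sum_{G':\,G\lhd G'}1/w(G').
\]
Choose $G_{n_0}$ uniformly. Given $G_n=G$, let $G_{n+s}=G'$ with probability $1/(w(G')Z(G))$, for each $G'$ with $G\lhd G'$. Define \emph{checkpoints} by $n_{j+1}=n_j+s\,t(n_j)$. \emph{Block} $j$ consists of the sizes $n_j\le n<n_{j+1}$.

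\medskip\noindent{\bf Step 2: The repairs.}
Let $G$ be the reference graph at a checkpoint $n=n_j$, and suppose it is good. Let $\phi_i$ be orthonormal eigenvectors for its nontrivial eigenvalues $\lambda_i$ with $|\lambda_i|\ge\rho-4\mu$, and let $\sigma_i$ be the sign of $\lambda_i$. There are $O(n^{3\eps/2})$ of them. The \emph{repair} $R_j$ is a list of $m$ independent switches $((a,a'),(y,y'))$, each with density
\begin{equation}\label{eq:tilt}
1-n^{1-3\eps}\sum_i\sigma_i\,\phi_i(a)\phi_i(y)
\end{equation}
relative to the uniform switch. By (G2) this lies in $[1/2,3/2]$, and it has mean $1$ because $\phi_i\perp\mathbf1$. The list $R_{-1}$ is empty.

\medskip\noindent{\bf Step 3: Screening.}
For block $j$, let $n=n_j$ and $G=G_n$. Form a list of $R_{j-1}$, then $R_j$, then the $t$ reference steps from $n_j$ to $n_{j+1}$, then $R_{j+1}$. It has at most $2t$ items. Scan them in order, \emph{marking} the edges of each item that is kept. An item is \emph{acceptable} if it is a patch on edges of $G$ and satisfies two conditions.
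\begin{enumerate}
\item[(i)] None of its edges is exceptional, close to another of its edges, or close to a marked edge.
\item[(ii)] Its \emph{overlap} $\sum_\sigma\sum_{x,y}\Gamma_\sigma(x,y)^2$ is at most $n^{-16\eps}$. Here $x$ ranges over the endpoints of its edges, and $y$ over the endpoints of its other edges and of the marked edges.
\end{enumerate}
An unacceptable item is replaced by the lexicographically first acceptable patch of the same kind, with the same new vertices. Each block is screened separately, starting from the original items.

\medskip\noindent{\bf Step 4: The output.}
For $0\le i<t$, obtain $F_{n_j+si}$ from $G$ by applying the following screened patches:
\begin{itemize}
\item all of $R_j$, and the first $i$ insertions;
\item all but the first $i$ switches of $R_{j-1}$;
\item the first $i$ switches of $R_{j+1}$.
\end{itemize}
By (i), the result is simple and $d$-regular.

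\section{Analysis of \Rh}

\begin{theorem}\label{th:main}
For every $d\ge3$ there are $c>0$, $n_0$, and graphs $F_n\in\Omega_n$, for all $n\ge n_0$ with $nd$ even, such that:
\begin{enumerate}
\item $\lambda(F_n)\le2\sqrt{d-1}-n^{-2/3+c}$.
\item $F_n$ and $F_{n+s}$ differ in $O(d)$ edges.
\item For all but a vanishing fraction of $n$, $F_{n+s}$ arises from $F_n$ by a single insertion.
\end{enumerate}
\end{theorem}

The proof also gives a statement about a single graph.

\begin{corollary}\label{cor}
For fixed $d\ge3$ and $\gamma>0$, with probability tending to $1$ a uniform graph in $\Omega_n$ can be made Ramanujan by at most $n^{1/3+\gamma}$ switches.
\end{corollary}

\subsection{The Reference Sequence}

The weights $1/w$ keep the reference graphs nearly uniform forever.

\begin{lemma}\label{lem:ref}
If $n_0$ is large, then for every $G\in\Omega_n$,
\[
\Pr\big[G_n=G\text{ and }X(G_k)\le\sqrt k\text{ for all }k<n\big]\le2/|\Omega_n|.
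\]
Given $G_n$, the next step is within total variation distance $O(1/n)$ of a uniform insertion.
\end{lemma}

\begin{proof}
A step deletes $r$ edges, or $r-1$ edges if there are two new vertices and they are adjacent. The contribution to $Z(G)$ of the steps that delete given edges is a bounded function of the pattern of equalities and adjacencies among their endpoints. Hence
\[
Z(G)=(nd)^r\,\E f_r+(nd)^{r-1}\,\E f_{r-1},
\]
where $f_k$ is a bounded function of the pattern of $k$ independent uniform directed edges.

For two such edges, each close pattern has probability $\theta/n+O(X(G)/n^2)$, with $\theta$ independent of $G$. Two different pairs in the list are both close with probability $O(n^{-2})$. Therefore
\[
Z(G)=z_n\big(1+O((1+X(G))/n^2)\big),
\]
where $z_n\asymp n^r$ depends only on $n$ and $d$. Apart from probability $O(1/n)$, the step deletes $r$ edges of which no two are close. All such steps have the same value of $w$, which proves the second claim.

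Next, $\sum_GZ(G)$ counts the graphs $G'$ with $w(G')>0$. Consider the subgraph of $G'$ induced by the new vertices and their neighbors. If it has at most one more edge than it has old vertices, then deleting the new vertices frees at least four half-edges, and at most one pair of them cannot be joined. In that case $w(G')>0$. The opposite case has probability $O(n^{-2})$ for a uniform $G'$. Since $X$ has bounded mean, $|\Omega_{n+s}|=(1+O(n^{-2}))\,z_n|\Omega_n|$.

Suppose the probability in the lemma is at most $c_n/|\Omega_n|$ for all $G$. Each $G'$ has $w(G')$ predecessors, and those with $X\le\sqrt n$ have $Z\ge z_n(1-O(n^{-3/2}))$. So we may take $c_{n+s}=c_n(1+O(n^{-3/2}))$. As $c_{n_0}=1$, all $c_n$ are at most $2$.
\end{proof}

\subsection{Spectral Analysis}

Fix a good checkpoint graph $G$ of size $n$ and a sign $\sigma$. We drop the subscript $\sigma$ and put
\[
K=H+H^2/\kappa+3\mu I .
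\]
Then $K\succeq\mu I$. Errors will be measured relative to $K$, so we write $Y^\natural=K^{-1/2}YK^{-1/2}$.

\begin{lemma}\label{lem:green}
For every vertex $x$, we have $K^{-1}(x,x)\lesssim n^{-1/4+\eps}$ and $\Gamma^2(x,x)\lesssim n^{1/4+\eps}$. On each non-exceptional edge, the $2\times2$ submatrix of $\Gamma$ is
\[
\begin{pmatrix}\sqrt q&-\sigma\\-\sigma&\sqrt q\end{pmatrix}^{-1}+O(n^{-100\eps}).
\]
\end{lemma}

\begin{proof}
By (G1), $H$ has $O(nx^{3/2})$ eigenvalues below any $x\ge\mu$. Summing over dyadic ranges of $x$ gives $\tr K^{-1}\lesssim n\sqrt\kappa$ and $\tr\Gamma^2\lesssim n/\sqrt\kappa$. The diagonal bounds follow from (G2).

Let $z=\sigma\rho+i\kappa$. On a nontrivial eigenvector, where $H$ has eigenvalue $h$, the eigenvalues of $\Gamma$ and $\sigma(z-A)^{-1}$ differ by $O(\kappa/(h+\kappa)^2)$. The constant vector contributes $O(1/n)$ to each entry. By (G2), the entries of the two matrices therefore differ by $O(n^{-1+\eps}\kappa\tr\Gamma^2+1/n)=O(n^{-1/4+\eps})$. By (G3) and the formula for the tree, the diagonal and off-diagonal entries of $\sigma(z-A)^{-1}$ on the edge are $\sqrt q/(q-1)$ and $\sigma/(q-1)$, up to $O(n^{-b}+\sqrt\kappa)$. These are the entries of the stated inverse.
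\end{proof}

\noindent{\bf The matrix of a patch.}
For a patch $p$, let $A_p^-$ be the adjacency matrix of the deleted edges, and $A_p^+$ that of the edges added between old vertices. Let $B_p$ be the adjacency matrix between the new vertices (rows) and the old ones (columns). On the endpoints of $p$ define
\[
M_p=\sqrt q\,I-\sigma A_p^-,\qquad \Delta_p=\sigma(A_p^--A_p^+)-B_p^\top B_p/\rho,\qquad T_p=M_p-M_p(M_p+\Delta_p)^{-1}M_p,
\]
and extend $\Delta_p$ and $T_p$ by zero.

For a switch, $M_p+\Delta_p=\sqrt q\,I-\sigma A_p^+$. For an insertion, it is $\sqrt q\,I-J/\rho$ on each group of $d$ endpoints, with least eigenvalue $(q-1)/\rho$. So $M_p$ and $M_p+\Delta_p$ are positive definite. Direct inversion shows that all diagonal entries of both inverses equal $\sqrt q/(q-1)$.

For an endpoint $x$, let $x'$ be the other end of its deleted edge, and let $v_x=\sqrt q\,e_x-\sigma e_{x'}$ be the column of $M_p$ at $x$. Since $T_p=M_p(M_p^{-1}-(M_p+\Delta_p)^{-1})M_p$ and the middle factor has zero diagonal,
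\begin{equation}\label{eq:T}
T_p=\sum_{x\ne y}c_{xy}\,v_xv_y^\top ,
\end{equation}
where the coefficients depend only on the kind of patch and its grouping. For a switch,
\begin{equation}\label{eq:Tsw}
T_p=\frac{\sigma}{q-1}\big(v_av_{a'}^\top+v_yv_{y'}^\top-v_av_y^\top-v_{a'}v_{y'}^\top+\text{transposes}\big).
\end{equation}
When averaging, we use these formulas to define $T_p$ even if the sampled edges are not disjoint. Let $P_p=\sum_x e_xe_x^\top$, summed over the endpoints of $p$. By Lemma~\ref{lem:green}, the Frobenius norms satisfy
\begin{equation}\label{eq:size}
\|T_p^\natural\|_F+\|P_p^\natural\|_F\lesssim n^{-1/4+\eps}.
\end{equation}

The next lemma says that the effects of well-separated patches add up.

\begin{lemma}\label{lem:add}
There is a constant $C$ with the following property. Let $F$ arise from $G$ by patches in which no two deleted edges are close. Let $S$ be the set of their endpoints, $\Gamma_S$ the submatrix of $\Gamma$ on $S$, and $M=\bigoplus_pM_p$. Suppose that, for both signs $\sigma$,
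\[
\|\Gamma_S-M^{-1}\|\le\delta\le1/C\qquad\text{and}\qquad K+\sum_pT_p-C\delta\sum_pP_p\succ3\mu I .
\]
Then $\lambda(F)\le\rho-\mu/C$.
\end{lemma}

\begin{proof}
Let $\Delta=\sum_p\Delta_p$. The matrices $M$ and $M+\Delta$ on $S$ are block diagonal, with eigenvalues between two positive constants. Hence $\Gamma_S^{-1}=M+O(\delta)$ and $\Gamma_S^{-1}+\Delta\succ0$. The latter matrix is the Schur complement of $\Gamma^{-1}+\Delta$ onto $S$, so $\Gamma^{-1}+\Delta\succ0$. The Woodbury identity gives
\[
(\Gamma^{-1}+\Delta)^{-1}=\Gamma-\Gamma T\Gamma,\qquad T=\Gamma_S^{-1}-\Gamma_S^{-1}(\Gamma_S^{-1}+\Delta)^{-1}\Gamma_S^{-1},
\]
with $T$ extended by zero. Moreover $\|T-\sum_pT_p\|=O(\delta)$, and this difference is supported on $S$. The hypothesis therefore gives $H+H^2/\kappa+T\succ0$.

Since $\Gamma^{-2}/\kappa-\Gamma^{-1}=H+H^2/\kappa$, multiplying by $\Gamma$ on both sides yields $\Gamma-\Gamma T\Gamma\prec I/\kappa$. Thus $\Gamma^{-1}+\Delta\succ\kappa I$, that is, $H+\Delta\succ0$.

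Let $\hat A$ be the adjacency matrix of $F$, and let $B$ be its block between new and old vertices. Take a vector $(f,g)$, with $f$ on the old vertices and $g$ on the new ones. If $\sigma=1$, require $f\perp\mathbf1$. The new vertices are pairwise non-adjacent, so completing the square gives
\[
(f,g)^\top(\rho I-\sigma\hat A)(f,g)=f^\top(H+\mu I+\Delta)f+\rho\,\|g-\sigma Bf/\rho\|^2 .
\]
As $\|B\|\le\sqrt d$, this is at least $(\mu/C)(\|f\|^2+\|g\|^2)$. The min-max principle bounds the second eigenvalue of $\hat A$ when $\sigma=1$, and the least eigenvalue when $\sigma=-1$.
\end{proof}

We now compute the mean effect of each kind of patch. An \emph{ideal} distribution is the uniform insertion in $G$, or the uniform switch in $G$ weighted by the density (\ref{eq:tilt}) of checkpoint $j-1$, $j$ or $j+1$. Eigenvectors from a neighboring checkpoint are restricted or padded with zeros to fit $G$. The total weight then need not be exactly $1$, which does no harm. Let $\Pi$ project onto the nontrivial eigenvectors of $G$ with $\sigma\lambda\ge\rho-4\mu$.

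\begin{lemma}\label{lem:mean}
Suppose the three checkpoints are good. Under each ideal distribution, $\E T_p\succeq-n^{-1/2}K$. Under the density of checkpoint $j$ itself, for a constant $c_1>0$,
\[
\E T_p\succeq c_1n^{-1-3\eps}\,\Pi-n^{-1/2}K .
\]
\end{lemma}

\begin{proof}
For a uniform directed edge $(x,x')$ of $G$,
\begin{equation}\label{eq:cancel}
\E\,v_xv_{x'}^\top=\frac{(q+1)A-2\sigma\sqrt q\,dI}{nd}=\frac{A-\sigma\rho I}{n},\qquad \E\,v_x=\frac{\sqrt q-\sigma}{n}\,\mathbf1 .
\end{equation}
The first expression vanishes at the end of the spectrum, which is the cancellation we need. By (\ref{eq:T}), the mean of $T_p$ for a uniform patch is a bounded combination of $(A-\sigma\rho I)/n$ and $J/n^2$. Both $(A-\sigma\rho I)^\natural$ and $(J/n)^\natural$ have bounded norm. So a uniform patch has $\|\E T_p^\natural\|=O(1/n)$.

It remains to add the contribution of each term $\phi=\phi_i$ in (\ref{eq:tilt}). Put
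\[
\alpha=(\sqrt q\,I-\sigma A/d)\phi,\qquad \beta=(\sqrt q\,A/d-\sigma I)\phi .
\]
Then $\E\,\phi(a)v_a=\alpha/n$ and $\E\,\phi(a)v_{a'}=\beta/n$. The two edges of a uniform switch are independent. Hence the terms of (\ref{eq:Tsw}) that involve both edges contribute
\begin{equation}\label{eq:gain}
(1+o(1))\,\frac{2\sigma\sigma_i}{q-1}\,n^{-1-3\eps}\,(\alpha\alpha^\top+\beta\beta^\top),
\end{equation}
where the scalar $1+o(1)$ accounts for the size of the checkpoint. The terms that involve one edge carry the factor $\E\,\phi(y)=O(t\|\phi\|_\infty/n)$. By (G2) and (\ref{eq:size}), their $\natural$-norm is $O(t/n)$.

If $\sigma_i=\sigma$, then (\ref{eq:gain}) is positive semidefinite. If also $\phi$ is an eigenvector of $G$ itself, then $\alpha=(\sqrt q-|\lambda_i|/d)\phi$, and the coefficient is at least $\sqrt q-1$. Summing over these $i$ gives the term $c_1n^{-1-3\eps}\Pi$.

Suppose $\sigma_i=-\sigma$. Neighboring checkpoints differ at $O(t)$ vertices, so $\|(A-\lambda_iI)\phi\|^2\lesssim tn^{-1+\eps}$. Since $\sigma\lambda_i\le-1$, the same bound holds for the squared norm of the component of $\phi$ in the spectral subspace where $\sigma A\ge0$. There $K\succeq\mu I$, and on the complement $K\succeq I$. Hence
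\[
\|K^{-1/2}\alpha\|^2+\|K^{-1/2}\beta\|^2\lesssim1+tn^{-1+\eps}/\mu\lesssim n^{6\eps},
\]
and (\ref{eq:gain}) has $\natural$-norm $O(n^{-1+3\eps})$.

There are $O(n^{3\eps/2})$ values of $i$, so all the errors sum to less than $n^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:block}
Condition on the reference sequence up to $n=n_j$, and suppose that its checkpoints are good. With probability $1-O(1/n)$, either checkpoint $j+1$ is not good, or the following holds: fewer than $20$ items are replaced in block $j$, and every graph $F$ of the block has $\lambda(F)\le\rho-\mu/C$.
\end{lemma}

\begin{proof}
Reveal the items in the order of screening. Stop before $R_{j+1}$ if checkpoint $j+1$ is not good. The switches of a repair are independent given the reference sequence, and the reference steps do not depend on the repairs. All reference graphs involved differ from $G$ in $O(t)$ edges. Together with Lemma~\ref{lem:ref}, this shows that the conditional law of each item is within $O(t/n)$ in total variation of an ideal distribution.

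\emph{Replacements.} A uniform patch violates (i) with probability $O(t/n)$. By Lemma~\ref{lem:green}, its expected overlap is $O(tn^{-3/4+\eps})=O(n^{-5/12+7\eps})$. Ideal densities are at most $3/2$. By Markov's inequality, each item is replaced with conditional probability $O(\pi)$, where
\[
\pi=n^{-5/12+23\eps}.
\]
In particular, acceptable replacements exist. Since $t\pi\lesssim n^{-0.054}$, the probability of $20$ or more replacements is $O((t\pi)^{20})=O(1/n)$.

\emph{Separation.} Multiply the overlap of each screened item by $n^{16\eps}$. The resulting variables lie in $[0,1]$, and their conditional means are $O(\pi)$. The exponential of their sum thus has expectation $1+o(1)$. So, except with probability $O(1/n)$, the total overlap is at most $n^{-16\eps}\log n$.

Twice the total overlap bounds the squared Frobenius norm of the part of $\Gamma_S$ that joins different marked edges. Lemma~\ref{lem:green} controls the $2\times2$ diagonal blocks. Hence, for every subset of the screened patches,
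\begin{equation}\label{eq:sep}
\|\Gamma_S-M^{-1}\|\le\delta:=n^{-7\eps}.
\end{equation}

\emph{Concentration.} The conditional law of a screened item is within $O(\pi)$ of an ideal distribution. By (\ref{eq:size}), the conditional means of $T_p^\natural$ and $P_p^\natural$ are then within $n^{-1/2}$ of their ideal values.

We use Azuma's inequality in Hilbert space~\cite{pinelis}: a martingale with $k$ increments of norm at most $L$ ever has norm $x$ or more with probability at most $2\exp(-x^2/(2kL^2))$. Apply it to the centered $T_p^\natural$ and $P_p^\natural$ in the Frobenius norm. Here $kL^2\lesssim n^{-1/6+8\eps}$. So, except with probability $O(1/n)$, all the centered partial sums have norm at most $n^{-\eps}$.

The patches of any graph in the block form at most four intervals of the list, and they include all $m$ switches of $R_j$. We have $tn^{-1/2}=o(1)$ and $mn^{-1-3\eps}\ge n^\eps\mu$. Lemma~\ref{lem:mean} therefore gives
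\[
\sum_pT_p\succeq c_1n^\eps\mu\,\Pi-o(1)K .
\]
The ideal mean of $P_p$ is at most $O(1/n)I$, and $K\succeq\mu I$. Hence $\sum_pP_p\preceq O(t/(n\mu))K=O(n^{5\eps})K$, and so $C\delta\sum_pP_p\preceq o(1)K$. Altogether,
\[
K+\sum_pT_p-C\delta\sum_pP_p\succeq\tfrac34K+c_1n^\eps\mu\,\Pi .
\]
The two matrices on the right commute. On the range of $\Pi$ the second exceeds $3\mu$. On the complement $H\succ3\mu I$, so $K\succ6\mu I$. The right side is therefore $\succ3\mu I$. A union bound over the two signs, (\ref{eq:sep}) and Lemma~\ref{lem:add} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Say that block $j$ \emph{fails} if any of the following occurs:
\begin{itemize}
\item checkpoint $j$ or $j+1$ is not good;
\item $X(G_k)>\sqrt k$ for some $k$ in the block;
\item $20$ or more items are replaced;
\item some graph $F_k$ of the block has $\lambda(F_k)>\rho-k^{-2/3+\eps/2}$.
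\end{itemize}
A uniform graph of size $k$ has $X>\sqrt k$ with probability $O(k^{-3})$. By Theorem~\ref{th:box} and Lemmas~\ref{lem:ref} and~\ref{lem:block}, block $j$ is the first to fail with probability $O(n_j^{-9/10})$. Checkpoints are at least $n^{1/3}$ apart, so these probabilities sum to $O(n_0^{-1/5})$. For large $n_0$, with positive probability no block ever fails. Fix such an outcome. It satisfies part 1 with $c=\eps/2$.

Within a block, a step applies one insertion, removes at most one switch and adds at most one switch. After the first $O(m)=o(t)$ steps of the block it applies only the insertion. This proves part 3, and it proves part 2 within blocks.

For the last step of block $j$, extend Step 4 to $i=t$. The result is $G_{n_j}$ with all $t$ insertions, $R_j$ and $R_{j+1}$, as screened in block $j$. The graph $F_{n_{j+1}}$ is $G_{n_{j+1}}$ with $R_j$ and $R_{j+1}$, as screened in block $j+1$. View each item as a signed change of the adjacency matrix. The two matrices are then the same sum, except for the items replaced in one of the two blocks. There are fewer than $40$ of these, and each changes $O(d)$ edges.
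\end{proof}

Corollary~\ref{cor} follows by taking $n_0=n$ and $\eps<\gamma/5$. The graph $F_{n_0}$ is a uniform graph with $m$ switches applied, and block $0$ fails with probability $o(1)$.

\section{Distributed Implementation of \Rh: Time and Message Complexity Analysis}\label{sec:dist}

We first record what no algorithm can improve.

\begin{lemma}
Every $G\in\Omega_n$ has $\lambda(G)\ge\rho-O(1/\log n)$. For even $d$, passing from $\Omega_n$ to $\Omega_{n+1}$ changes at least $3d/2$ edges.
\end{lemma}

\begin{proof}
The first claim is the Alon--Boppana bound~\cite{nilli}. For the second, the new node needs $d$ edges while the number of edges grows by $d/2$. So at least $d/2$ edges are dropped.
\end{proof}

\begin{theorem}\label{th:dist}
Let $d\ge4$ be even. There is a deterministic algorithm that, against any adversary, makes the network isomorphic to the graph $F_n$ of Theorem~\ref{th:main} after each step, where $n$ is the current size. Each repair changes $O(d)$ edges and uses $O(\log n)$ rounds and $O(\log n)$ messages of $O(\log n)$ bits.
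\end{theorem}

\begin{proof}
\emph{Agreeing on the graphs.} Each block of the experiment involves finitely many choices, with computable probabilities, and its failure is decidable. The probability that the first failure comes after block $j$ has an explicit bound that tends to $0$. So for any finite prefix of choices, the probability of making those choices and never failing can be computed to any precision. Starting from the empty prefix, search repeatedly for a one-choice extension for which this probability is positive. The search always terminates, and no block fails on the resulting infinite outcome. Thus every node can compute the same graph $F_n$ from $n$.

\emph{Records.} The nodes hold distinct labels in $[n]$, and their edges form $F_n$. The \emph{record} of the node with label $i$ contains $i$, the addresses of its $d$ neighbors, and the addresses of the labels $\lfloor i/2\rfloor$, $2i$ and $2i+1$ where these exist. The record of label $1$ also contains $n$. Each node keeps copies of its neighbors' records. Any node can learn $n$, or the address of any label, with $O(\log n)$ queries along this binary directory.

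\emph{Insertion.} The node known to the newcomer coordinates the repair. The newcomer receives label $n+1$, and the target is $F_{n+1}$.

\emph{Deletion.} All neighbors of the deleted node $v$ hold its record, and the one with the least address coordinates. It uses its copy whenever a directory search passes through $v$. Unless $v$ had label $n$, the node with label $n$ takes over the label of $v$. The target is $F_{n-1}$.

In both cases, part 2 of Theorem~\ref{th:main} shows that $O(d)$ edges and $O(d)$ records change. The coordinator computes the changes, looks up all the addresses involved, and then sends out the new records. Their owners adjust their edges and send copies to their neighbors. For fixed $d$ this takes $O(\log n)$ rounds and messages.
\end{proof}

\section{Conclusion}

Ramanujan graphs of every degree can be linked into a sequence with $O(d)$ edge changes per step. For even degree, this lets a network keep an asymptotically optimal spectral gap through any sequence of adversarial insertions and deletions, with a number of edge changes that is optimal up to a constant factor.

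Some questions remain. Our protocol relies on free local computation, and we do not know how to compute $F_n$ deterministically in polynomial time. Can this be done, perhaps in time polylogarithmic in $n$ per neighbor query? Can every step, and not only almost every step, be a single insertion? Can the Ramanujan bound be restored quickly when many nodes are deleted at once?

\end{document}
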